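\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\FU}{\mathfrak{U}}
\newcommand{\LB}{\mathsf{LB}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Kernels in a quasi-abelian heart]{Kernels in a quasi-abelian heart and Grothendieck's completeness problem}
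\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the quasi-abelian category of countable unions of Banach spaces, the complete objects are not closed under kernels. This gives a negative answer to Grothendieck's question of whether every regular LB-space is complete. More precisely, there is a regular LB-space that is not sequentially complete, and a sequentially complete LB-space that is not complete.

It follows that the category of complete LB-spaces is not preabelian, although for topologically exact sequences it is derived equivalent to the category of all LB-spaces. We also obtain a complete LB-space $X$ such that $C(K,X)$ is not bornological for any infinite compact space $K$.
\end{abstract}
\maketitle

\section{Introduction}

Quasi-abelian categories are additive categories with kernels and cokernels in which the kernel-cokernel pairs form an exact structure. Their theory was developed by Schneiders \cite{Sch} and Rump \cite{Rum}, with two families of examples in view.
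\begin{enumerate}[(i)]
\item In representation theory, there are torsion classes and the hearts of twin cotorsion pairs. Nakaoka \cite{Nak} showed that these hearts are semi-abelian. Shah \cite{Sha} showed that they are quasi-abelian under a hypothesis that covers the categories of Buan and Marsh \cite{BM}.
\item In functional analysis, there are the categories of Banach spaces, of Fr\'echet spaces and of complete bornological spaces.
\end{enumerate}

For the first family, the question raised by \cite{Sha} has been settled: Liu, Yang and Zhou \cite{LYZ} proved that every such heart is quasi-abelian. Conversely, every quasi-abelian category is a heart (see Remark \ref{rem:heart}). The same programme of deciding which categories are preabelian, quasi-abelian or integral was taken up for the second family by Hassoun, Shah and Wegner \cite{HSW}. There it meets an old problem about \emph{LB-spaces}, the Hausdorff countable inductive limits of Banach spaces. That problem is the subject of this article.

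An LB-space is \emph{regular} if each of its bounded sets is bounded in one of the Banach spaces. It is classical that
\begin{equation}\label{eqn:chain}
\text{complete}\implies\text{sequentially complete}\implies\text{regular}.
\end{equation}
The question of whether every regular LB-space is complete goes back to Grothendieck's work in the 1950s \cite{Gro}; see \cite{Bie} and \cite{PB}. The answer is positive in important cases, for instance under the compactness hypothesis of Mujica \cite{Muj}. Dierolf and Doma\'nski \cite{DD} showed that a positive answer in general would imply that $C(\beta\BN,X)$ is bornological for each complete LB-space $X$. Wegner \cite{Weg} recently compared the derived categories of the complete and the regular LB-spaces, and proved that one of the comparison functors is an equivalence. We know of no earlier solution of the problem.

LB-spaces form a full subcategory of a quasi-abelian category $\CB$, whose objects need not be Hausdorff. The regular LB-spaces are exactly the kernels in $\CB$ of morphisms with complete domain (see Proposition \ref{prop:kernels}). Thus Grothendieck's question asks whether the complete objects of $\CB$ are closed under taking such kernels.

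Our main result shows that they are not. Every object $G$ of $\CB$ is a quotient of a complete object by a regular object $E$ that carries the subspace topology, and $E$ is complete if and only if $G$ is Hausdorff (see Theorem \ref{thm:main}). Hence \emph{each} non-Hausdorff object of $\CB$ yields a counterexample (see Corollary \ref{cor:grothendieck}). A finer version of the construction shows that neither implication in \eqref{eqn:chain} can be reversed, even for separable Banach spaces (see Theorems \ref{thm:notseq} and \ref{thm:seq}).

The category of complete LB-spaces therefore falls outside the hierarchy considered in \cite{Sha} and \cite{HSW}, as it lacks cokernels (see Theorem \ref{thm:cokernels}). Nevertheless, for topologically exact sequences it has the same bounded derived category as $\CB$ (see Theorem \ref{thm:derived}). We also answer in the negative the question on spaces of continuous functions mentioned above (see Theorem \ref{thm:CK}).

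Two ingredients are adapted from earlier work. Covering a Banach space by the $\ell^1$-sum of its finite-dimensional subspaces is an idea of Johnson \cite{Joh}. The existence of non-Hausdorff objects in $\CB$ is classical (see \cite{Wae}), although we need a particular one.

The article is arranged as follows. In \S\ref{sec:prelim} we introduce $\CB$ and recall what we need about LB-spaces. The main result is proved in \S\ref{sec:main}, and sequential completeness is treated in \S\ref{sec:seq}. In \S\ref{sec:cat} we study the category of complete LB-spaces. Finally, \S\ref{sec:CK} contains the application to continuous functions.

\section{Preliminaries}\label{sec:prelim}

Vector spaces are over $\BK=\mathbb{R}$ or $\mathbb{C}$, and $\BN=\{1,2,\dots\}$. The letter $\eps$ always denotes a sequence $(\eps_k)_{k\in\BN}$ of positive real numbers.

\subsection{The quasi-abelian category $\CB$}

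\begin{defn}\cite{Sch,Rum}
An additive category is \emph{preabelian} if it has kernels and cokernels. It is \emph{quasi-abelian} if, in addition, pushouts of kernels are kernels and pullbacks of cokernels are cokernels. In this case its kernel-cokernel pairs are called \emph{conflations}.
\end{defn}

\begin{rem}\label{rem:heart}
The bounded derived category of a quasi-abelian category $\mathcal{E}$ has a left and a right $t$-structure, and the intersection of their hearts is $\mathcal{E}$ (see \cite[\S1.2]{Sch}). Their aisles satisfy $D_L^{\leq0}\subseteq D_R^{\leq0}\subseteq D_L^{\leq1}$. It follows that $((D_L^{\leq-1},D_L^{\geq1}),(D_R^{\leq-1},D_R^{\geq1}))$ is a twin cotorsion pair with heart $\mathcal{E}$.
\end{rem}

\begin{defn}
An object of $\CB$ is a vector space $G$ given as the union of Banach spaces $G_1\subseteq G_2\subseteq\cdots$, called its \emph{steps}, with contractive inclusions. We write $\|\cdot\|_k$ for the norm of $G_k$ and $B_k(G)$ for its closed unit ball. A morphism in $\CB$ is a linear map that sends each step boundedly into some step.
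\end{defn}

This is the category of complete bornological spaces with a countable base. It is closed under closed subspaces and their quotients in the quasi-abelian category of all complete bornological spaces \cite{PS}, so it is quasi-abelian.

The kernel of a morphism $q\colon X\to G$ is $E=\Ker q$, with steps $E_k=E\cap X_k$. Note that $E_k$ is closed in $X_k$, as it is the kernel of a bounded map $X_k\to G_m$ for some $m$. The sequence $E\to X\to G$ is a conflation exactly when each $B_k(G)$ lies in a multiple of some $q(B_m(X))$.

\subsection{LB-spaces}

We refer to \cite{Bie} and \cite{PB} for the standard facts in this subsection. Each object $G$ of $\CB$ carries the finest locally convex topology for which the inclusions $G_k\to G$ are continuous. The sets
\[
U_\eps(G)=\bigcup_{m\in\BN}\ \sum_{k\leq m}\eps_kB_k(G)
\]
form a base of neighbourhoods of $0$. A seminorm is continuous if and only if it is bounded on every $B_k(G)$. Morphisms are continuous, and cokernels are open maps. We stress that a kernel $E\to X$ need not be a topological embedding.

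\begin{defn}
An object $G$ of $\CB$ is an \emph{LB-space} if it is Hausdorff. An LB-space is \emph{regular} if each bounded subset is contained and bounded in some step. We denote by $\Com\subseteq\Reg\subseteq\LB$ the full subcategories of $\CB$ consisting of the complete, the regular and all LB-spaces, respectively.
\end{defn}

By Grothendieck's factorisation theorem, the morphisms of $\LB$ are precisely the continuous linear maps. Every LB-space is \emph{bornological}, that is, each seminorm that is bounded on bounded sets is continuous.

\begin{lem}\label{lem:compact}
Let $X\in\CB$. Suppose that $X$ has a Hausdorff locally convex topology in which every $B_k(X)$ is compact.
\begin{enumerate}[(i)]
\item \emph{\cite{Muj}} The object $X$ is a complete LB-space.
\item If $y_l\to0$ in $X$, then for each $\eps$ there is $m\in\BN$ such that $y_l\in\sum_{k\leq m}\eps_kB_k(X)$ for all large $l$.
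\item The space $X$ is regular.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Mujica's theorem. The given topology is coarser than that of $X$, so the sets $C_m=\sum_{k\leq m}\eps_kB_k(X)$ are closed in $X$. If (ii) fails, then there are $l_1<l_2<\cdots$ with $y_{l_m}\notin C_m$. Choose continuous functionals $f_m$ with $|f_m|\leq1$ on $C_m$ and $|f_m(y_{l_m})|>1$. The seminorm $\sup_m|f_m|$ is bounded on each $B_k(X)$, hence continuous. This contradicts $y_{l_m}\to0$.

For (iii), suppose that a bounded set $B$ is not bounded in any step. Choose $y_l\in l^{-1}B$ with $y_l\notin lB_l(X)$. Then $y_l\to0$, which contradicts (ii) for the constant sequence $\eps_k=1$.
\end{proof}

\begin{prop}\label{prop:kernels}
An object of $\CB$ is a regular LB-space if and only if it is the kernel of a morphism whose domain is complete.
\end{prop}

\begin{proof}
Let $E\to X$ be a kernel with $X$ complete, and hence regular. The inclusion is continuous, so $E$ is Hausdorff and a bounded subset of $E$ is bounded in some $X_k$. Such a subset is then bounded in $E_k=E\cap X_k$.

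Conversely, let $E$ be regular. Let $X_k$ be the Banach space whose unit ball is the bipolar of $B_k(E)$ in the algebraic dual of $E'$. These balls are weakly compact, so $X=\bigcup_kX_k$ is complete by Lemma \ref{lem:compact}. The set $E\cap B_k(X)$ is the closure of $B_k(E)$ in $E$, and so it is bounded in some $E_m$. Hence the spaces $E\cap X_k$ are closed in $X_k$ and define the object $E$. Thus $E$ is the kernel of $X\to X/E$.
\end{proof}

\section{Main result: a regular kernel that is not complete}\label{sec:main}

Fix an object $G$ of $\CB$. We shall cover $G$ by a sum of finite-dimensional spaces.

\begin{defn}\label{def:cover}
A \emph{piece} of $G$ is a finite set $j$ of pairs $(v,k)$ with $k\in\BN$ and $v\in B_k(G)$. Let $F_j\subseteq G$ be the span of the vectors occurring in $j$. Let $\|\cdot\|_{j,k}\colon F_j\to[0,\infty]$ be the gauge of the absolutely convex hull of
\[
\{0\}\cup\{v\mid(v,i)\in j\text{ for some }i\leq k\}.
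\]
For a set $\CJ$ of pieces, define $X=X(\CJ)=\bigcup_kX_k$ by
\[
X_k=\Bigl\{y\in\prod_{j\in\CJ}F_j\Bigm|\|y\|_k:=\sum_{j\in\CJ}\|y(j)\|_{j,k}<\infty\Bigr\}.
\]
Define $q\colon X\to G$ by $q(y)=\sum_jy(j)$, and set $E=E(\CJ)=\Ker q$. For $v\in F_j$, we write $v\delta_j$ for the element of $X$ that equals $v$ at $j$ and is zero elsewhere.
\end{defn}

Each $X_k$ is an $\ell^1$-sum of finite-dimensional normed spaces, so $X$ is an object of $\CB$. Since $\|v\|_k\leq\|v\|_{j,k}$, the series $q(y)$ converges absolutely in $G_k$ for $y\in X_k$. Thus $q$ restricts to contractions $X_k\to G_k$.

\begin{lem}\label{lem:cover}
For any set $\CJ$ of pieces, $X(\CJ)$ is complete and $E(\CJ)$ is regular.
\end{lem}

\begin{proof}
Give $\prod_jF_j$ the product of the usual topologies. Each $\|\cdot\|_{j,k}$ is lower semicontinuous with compact unit ball. Hence $B_k(X)$ is a closed subset of a product of compact sets. Now apply Lemma \ref{lem:compact} and Proposition \ref{prop:kernels}.
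\end{proof}

We write $\widehat{E}$ for the completion of a locally convex space $E$, and $\overline{\{0\}}$ for the closure of zero in $G$.

\begin{thm}\label{thm:main}
Every object $G$ of $\CB$ fits into a conflation $E\to X\overset{q}{\to}G$ such that $X$ is complete, $E$ is regular and $E\to X$ is a topological embedding. Moreover,
\[
\widehat{E}=q^{-1}\bigl(\overline{\{0\}}\bigr).
\]
In particular, $\widehat{E}/E\cong\overline{\{0\}}$ as vector spaces, and $E$ is complete if and only if $G$ is Hausdorff.
\end{thm}

\begin{proof}
Let $\CJ$ be the set of all pieces of $G$. Then $q(B_k(X))=B_k(G)$, so we have a conflation. By Lemma \ref{lem:cover}, $X$ is complete and $E$ is regular.

We claim that $E\cap U_\eps(X)\subseteq U_{2\eps}(E)$. Suppose that $y=y_1+\dots+y_m$ lies in $E$, where $y_k\in\eps_kB_k(X)$. The vectors $v_k=q(y_k)\in\eps_kB_k(G)$ have sum zero. Consider the piece $j=\{(v_k/\eps_k,k)\mid k\leq m\}$. Then $\sum_kv_k\delta_j=0$, so
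\[
y=\sum_{k\leq m}(y_k-v_k\delta_j).
\]
The $k$-th summand lies in $E$ and has norm at most $2\eps_k$ in $X_k$. This proves the claim, and hence $E\to X$ is a topological embedding.

As $X$ is complete, $\widehat{E}$ is the closure of $E$ in $X$. Since $q$ is continuous and open with kernel $E$, this closure is $q^{-1}(\overline{\{0\}})$.
\end{proof}

Any non-Hausdorff object may now be used. We construct one that will also serve in \S\ref{sec:seq} and \S\ref{sec:CK}.

\begin{defn}\label{def:G}
Let $S=\BN^3$. Throughout, the coordinates of $\sigma\in S$ are denoted by $(n,p,r)$. Let $\Gamma$ be the set of symbols $g$ and $a_\sigma,b_\sigma,c_\sigma$ for $\sigma\in S$, which we call \emph{generators}. We give $g$ and $a_\sigma$ \emph{level} $1$, we give $b_\sigma$ level $n$, and we give $c_\sigma$ level $n+p$. Let $\Gamma_k$ be the set of generators of level at most $k$, and put
\[
L_k=\ell^1(\Gamma_k),\qquad
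\rho_\sigma=g-\tfrac1na_\sigma-\tfrac1pb_\sigma-\tfrac1rc_\sigma\in L_{n+p}.
\]
Let $R_k\subseteq L_k$ consist of the sums $\sum_{n+p\leq k}\mu_\sigma\rho_\sigma$ with $\mu\in\ell^1(S)$. Set $G_k=L_k/R_k$.
\end{defn}

The coefficients of the $a_\sigma$ show that such a sum has norm at least $k^{-1}\sum_{n+p\leq k}|\mu_\sigma|$, so $R_k$ is closed. The coefficients of the $c_\sigma$ show that $R_{k+1}\cap L_k=R_k$, so $G_k\to G_{k+1}$ is injective. Hence $G=\bigcup_kG_k$ is an object of $\CB$. \emph{From now on, $G$ denotes this object} unless we say otherwise. We use the same symbols for the generators and their classes, so that in $G$ we have
\begin{equation}\label{eqn:relation}
g=\tfrac1na_\sigma+\tfrac1pb_\sigma+\tfrac1rc_\sigma\qquad(\sigma\in S).
\end{equation}

A bounded function on $\Gamma_k$ that annihilates $\rho_\sigma$ whenever $n+p\leq k$ defines a functional on $G_k$, whose norm is the supremum norm of the function. In particular, there is a functional $\phi_k$ on $G_k$ with
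\begin{equation}\label{eqn:phi}
\phi_k(g)=1,\qquad\phi_k(a_\sigma)=n\ \text{ if }n+p\leq k,
\end{equation}
that vanishes on all other generators in $\Gamma_k$.

\begin{lem}\label{lem:G}
In $G$ we have $g\neq0$ and $\overline{\{0\}}=\BK g$.
\end{lem}

\begin{proof}
Since $\phi_k(g)=1$ for all $k$, we have $g\neq0$. Given $\eps$, choose $n\geq2$, then $p$, and then $r$, so that
\begin{equation}\label{eqn:small}
1/n\leq\eps_1,\qquad1/p\leq\eps_n,\qquad1/r\leq\eps_{n+p}.
\end{equation}
Then $g\in U_\eps(G)$ by \eqref{eqn:relation}, and so $g\in\overline{\{0\}}$.

Conversely, suppose that $w=\lambda g+\sum_\sigma(\alpha_\sigma a_\sigma+\beta_\sigma b_\sigma+\gamma_\sigma c_\sigma)\in L_k$ represents an element of $\overline{\{0\}}$. For each $\sigma$, the expressions $n\alpha_\sigma-r\gamma_\sigma$ and $p\beta_\sigma-r\gamma_\sigma$ define continuous functionals on $G$. Hence $n\alpha_\sigma=p\beta_\sigma=r\gamma_\sigma$; call this number $\mu_\sigma$. It vanishes unless $n+p\leq k$, so $\sum|\mu_\sigma|\leq k\|w\|$. Therefore $w+\sum\mu_\sigma\rho_\sigma$ is a multiple of $g$.
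\end{proof}

\begin{cor}\label{cor:grothendieck}
There is a regular LB-space $E$ that is not complete. Moreover, $E$ has codimension one in $\widehat{E}$, and $\widehat{E}$ is not bornological.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $G$. By Lemma \ref{lem:G}, there is a non-zero linear functional $\chi$ on $\widehat{E}$ with $q(y)=\chi(y)g$. Its kernel $E$ is dense, so $\chi$ is not continuous. A bounded subset of $\widehat{E}$ is bounded in some $X_k$, and on $\widehat{E}\cap X_k$ we have $\chi=\phi_k\circ q$. Thus $\chi$ is bounded on bounded sets.
\end{proof}

\begin{rem}
There is no conflict with Mujica's theorem. The map $q$ is not continuous for the product topology on $B_k(X)$, and the balls of $E$ are not compact in that topology.
\end{rem}

\section{Sequential completeness}\label{sec:seq}

We now use fewer pieces. We regard a finite subset $j\subseteq S$ as the piece of $G$ formed by $g$ and the $a_\sigma,b_\sigma,c_\sigma$ with $\sigma\in j$, each paired with its level. Let $\CJ_\infty$ be the set of all finite subsets of $S$, and let $\CJ_2$ be the set of subsets with at most two elements. Both are countable, so the resulting spaces have separable steps. Put $z_j=g\delta_j$.

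\begin{prop}\label{prop:embedding}
Let $\CJ$ be $\CJ_2$ or $\CJ_\infty$. Then $E\to X\to G$ is a conflation, $E\to X$ is a topological embedding, and $\widehat{E}=E\oplus\BK z_\emptyset$. The space $\widehat{E}$ is not bornological.
\end{prop}

\begin{proof}
For $\tau\in S$, define compatible contractions $s_\tau\colon L_k\to X_k$ by
\[
s_\tau(g)=z_{\{\tau\}},\qquad s_\tau(v)=v\delta_{\{\sigma,\tau\}}\quad\text{for }v\in\{a_\sigma,b_\sigma,c_\sigma\}.
\]
Then $qs_\tau$ is the quotient map $L_k\to G_k$, so we have a conflation. Moreover, $s_\tau(\rho_\sigma)=z_{\{\tau\}}-z_{\{\sigma,\tau\}}$ by \eqref{eqn:relation}.

Suppose that $y=y_1+\dots+y_m$ lies in $E$, where $y_k\in\eps_kB_k(X)$. Choose representatives $w_k\in L_k$ of $q(y_k)$ with $\|w_k\|\leq2\eps_k$. Since $q(y)=0$, we have $\sum_kw_k=\sum_\sigma\mu_\sigma\rho_\sigma\in R_m$ for some $\mu\in\ell^1(S)$. For any $\tau\in S$, we obtain
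\[
y=\sum_{k\leq m}\bigl(y_k-s_\tau(w_k)\bigr)+\sum_\sigma\mu_\sigma\bigl(z_{\{\tau\}}-z_{\{\sigma,\tau\}}\bigr).
\]
The first sum lies in $U_{3\eps}(E)$.

Write $\tau=(n',p',r')$. The pieces $\{\tau\}$ and $\{\sigma,\tau\}$ both contain $a_\tau,b_\tau,c_\tau$. For each of these three vectors $v$, the element $v\delta_{\{\tau\}}-v\delta_{\{\sigma,\tau\}}$ lies in $E$ and has norm at most $2$ at the level of $v$. Applying \eqref{eqn:relation} for $\tau$, we see that the second sum lies in
\[
2\|\mu\|_1\Bigl(\tfrac1{n'}B_1(E)+\tfrac1{p'}B_{n'}(E)+\tfrac1{r'}B_{n'+p'}(E)\Bigr).
\]
As $\mu$ does not depend on $\tau$, we may choose $n'\geq2$, $p'$ and $r'$ successively so that this set is contained in $U_\eps(E)$. Hence $E\cap U_\eps(X)\subseteq U_{4\eps}(E)$, and $E\to X$ is a topological embedding.

The remaining statements follow exactly as in Theorem \ref{thm:main} and Corollary \ref{cor:grothendieck}.
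\end{proof}

\begin{thm}\label{thm:notseq}
The LB-space $E(\CJ_\infty)$ is regular but not sequentially complete.
\end{thm}

\begin{proof}
Regularity is Lemma \ref{lem:cover}. Let $S_l=\{1,\dots,l\}^3$. Given $\eps$, choose $\sigma$ as in \eqref{eqn:small}. Then $z_{S_l}\in U_\eps(X)$ as soon as $\sigma\in S_l$, by \eqref{eqn:relation}. Thus $z_{S_l}\to0$ in $X$. The elements $z_\emptyset-z_{S_l}$ of $E$ therefore converge in $X$ to $z_\emptyset\notin E$. By Proposition \ref{prop:embedding}, they form a Cauchy sequence in $E$ with no limit in $E$.
\end{proof}

\begin{rem}
It is asserted in \cite{Kuc} that every regular LF-space is sequentially complete. Theorem \ref{thm:notseq} shows that this fails already for LB-spaces.
\end{rem}

The sequence above uses more and more of the relations \eqref{eqn:relation} within a single piece. We show next that no sequence can do the same job when each piece contains at most two relations.

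\begin{thm}\label{thm:seq}
The LB-space $E(\CJ_2)$ is sequentially complete but not complete.
\end{thm}

\begin{proof}
By Proposition \ref{prop:embedding}, it remains only to show that $E$ is sequentially closed in $X$. Suppose that $e_l\to x$ in $X$ with $e_l\in E$. Then $q(x)=\kappa g$ for some $\kappa\in\BK$, and we must prove that $\kappa=0$.

The elements $y_l=x-e_l$ tend to zero and satisfy $q(y_l)=\kappa g$. Since $X$ is regular, there are $k$ and $C$ with $\|y_l\|_k\leq C$ for all $l$. Write $t(\sigma)=(n,p)\in\BN^2$. After passing to a subsequence, we may assume that
\[
\omega(t)=\lim_{l\to\infty}\ \sum_{j\,:\,t\in t(j)}\|y_l(j)\|_{j,k}
\]
exists for every $t\in\BN^2$. Each set $t(j)$ has at most two elements, so $\sum_t\omega(t)\leq2C$. Fix $\eta>0$, and choose a finite set $P\subseteq\BN^2$ with $\sum_{t\notin P}\omega(t)<\eta$.

Define a function $f$ on $\Gamma$ by $f(g)=1$ and
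\[
\bigl(f(a_\sigma),f(b_\sigma),f(c_\sigma)\bigr)=
\begin{cases}
(n,0,0)&\text{if }n\leq k,\\
(0,p,0)&\text{if }n>k\text{ and }t(\sigma)\in P,\\
(0,0,r)&\text{if }n>k\text{ and }t(\sigma)\notin P.
\end{cases}
\]
This function annihilates every $\rho_\sigma$. The only linear relations among the generators in a piece $j$ are the combinations of the $\rho_\sigma$ with $\sigma\in j$, as one sees from the coefficients of the $c_\sigma$. Hence $f$ defines a linear functional on each $F_j$. Also $|f|\leq k$ on $\Gamma_k$, so $f$ defines a bounded functional on $G_k$. These functionals agree on vectors $v\in F_j$ with $\|v\|_{j,k}<\infty$. Therefore
\begin{equation}\label{eqn:kappa}
\kappa=\sum_jf(y_l(j)),\qquad|f(y_l(j))|\leq k\|y_l(j)\|_{j,k}.
\end{equation}

Choose $M\geq k$ such that $M\geq p$ for all $(n,p)\in P$. Choose $\eps$ with $M\sum_i\eps_i<\eta$. By Lemma \ref{lem:compact}(ii), there is $m$ such that $y_l\in\sum_{i\leq m}\eps_iB_i(X)$ for all large $l$. Let
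\[
A=\{(n,p)\in\BN^2\setminus P\mid n+p\leq m\},
\]
which is a finite set. We split the sum in \eqref{eqn:kappa} according to whether $t(j)$ meets $A$.

Suppose that $t(j)\cap A=\emptyset$. Then $f$ vanishes on every $c_\sigma$ of level at most $m$ with $\sigma\in j$. Thus $|f|\leq M$ on all generators in $j$ of level at most $m$, and $|f(v)|\leq M\|v\|_{j,i}$ for $v\in F_j$ and $i\leq m$. For large $l$, these pieces together contribute at most $M\sum_i\eps_i<\eta$ in absolute value.

The other pieces contribute at most
\[
k\sum_{t\in A}\ \sum_{j\,:\,t\in t(j)}\|y_l(j)\|_{j,k}.
\]
Since $A$ is finite, this tends to $k\sum_{t\in A}\omega(t)<k\eta$. We conclude that $|\kappa|\leq(k+1)\eta$. As $\eta$ was arbitrary, $\kappa=0$.
\end{proof}

\section{The category of complete LB-spaces}\label{sec:cat}

\begin{thm}\label{thm:cokernels}
The category $\Com$ is not preabelian: there is an inclusion of a closed topological subspace that has no cokernel in $\Com$.
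\end{thm}

\begin{proof}
Let $E$ be as in Corollary \ref{cor:grothendieck}. Since $E$ is Hausdorff, Theorem \ref{thm:main} gives a conflation $Y\to Z\to E$ in which $Y$ and $Z$ are complete and $Y$ is a closed topological subspace of $Z$.

Suppose that $Y\to Z$ has a cokernel $Z\to C$ in $\Com$. This induces a morphism $u\colon E\to C$. For every Banach space $W$, composition with $u$ is a bijection $\Hom(C,W)\to\Hom(E,W)$. Injectivity for $W=\BK$ shows that $u$ has dense image. Every continuous seminorm on $E$ has the form $\|h(\cdot)\|$ for a morphism $h$ to a Banach space, so surjectivity shows that $u$ is a topological embedding. Hence $C\cong\widehat{E}$. This is impossible, because $C$ is bornological and $\widehat{E}$ is not.
\end{proof}

In contrast, derived categories do not detect the difference between regular and complete spaces. We use the following exact structure.

\begin{defn}
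A conflation $E\to X\to H$ in $\CB$ is \emph{topological} if $E\to X$ is a topological embedding.
\end{defn}

By the Hahn-Banach theorem, a conflation is topological if and only if it stays exact under $\Hom(-,\ell^\infty(I))$ for every set $I$. Hence the topological conflations form an exact structure on $\CB$ (see \cite[\S1]{DRSS}). We denote the associated bounded derived categories by $D^b_{\mathrm{top}}$.

\begin{lem}
The subcategories $\Com$, $\Reg$ and $\LB$ are closed under extensions by topological conflations.
\end{lem}

\begin{proof}
Being Hausdorff and being complete are three-space properties \cite{RD}. Now let $E\to X\overset{q}{\to}H$ be a topological conflation with $E$ and $H$ regular, and let $B\subseteq X$ be bounded. Then $q(B)\subseteq q(\lambda B_m(X))$ for some $\lambda$ and $m$. Thus $B\subseteq\lambda B_m(X)+B'$, where $B'=E\cap(B+\lambda B_m(X))$. The set $B'$ is bounded in $X$, hence in $E$, and hence in a step of $E$. So $B$ is bounded in a step of $X$.
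\end{proof}

\begin{thm}\label{thm:derived}
Let $H$ be an object of $\CB$. The least length of a resolution of $H$ by complete objects, spliced from topological conflations, is $0$ if $H$ is complete, is $1$ if $H$ is Hausdorff but not complete, and is $2$ otherwise. The inclusions induce triangle equivalences
\[
D^b_{\mathrm{top}}(\Com)\simeq D^b_{\mathrm{top}}(\Reg)\simeq D^b_{\mathrm{top}}(\LB)\simeq D^b_{\mathrm{top}}(\CB).
\]
\end{thm}

\begin{proof}
Theorem \ref{thm:main} gives a resolution of length one if $H$ is Hausdorff. In general the kernel it provides is Hausdorff, and a second application gives a resolution of length two. If $H$ has a resolution of length one, then it is the quotient of a Hausdorff space by a complete, hence closed, subspace. In that case $H$ is Hausdorff. This proves the first statement.

Let $\mathcal{E}$ be one of $\Reg$, $\LB$ and $\CB$. Suppose that $H''\to H'\to C$ is a topological conflation in $\mathcal{E}$ with $C$ complete. Choose a topological deflation $X\to H'$ with $X$ complete. The composite $X\to C$ is a topological deflation, and its kernel is a closed topological subspace of $X$, hence complete. Thus every conflation in $\mathcal{E}$ that ends in $C$ receives a morphism, which is the identity on $C$, from a conflation in $\Com$.

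By the dual of \cite[Thm. 12.1]{Kel}, this condition implies that the functor $D^b_{\mathrm{top}}(\Com)\to D^b_{\mathrm{top}}(\mathcal{E})$ is fully faithful. Its essential image is triangulated and contains $\mathcal{E}$ by the first statement, so it is an equivalence.
\end{proof}

\section{An application to spaces of continuous functions}\label{sec:CK}

For a compact Hausdorff space $K$ and a locally convex space $X$, we give the space $C(K,X)$ of continuous functions the topology of uniform convergence. It has long been asked whether $C(K,X)$ is bornological whenever $X$ is an LB-space; see \cite{Bie} and \cite{DD}.

\begin{thm}\label{thm:CK}
The space $X=X(\CJ_\infty)$ is a complete LB-space with separable steps such that $C(K,X)$ is not bornological for any infinite compact Hausdorff space $K$.
\end{thm}

\begin{proof}
For $t=(n,p)\in\BN^2$, there is a continuous functional $\theta_t$ on $G$ with $\theta_t(a_\sigma)=n$ and $\theta_t(b_\sigma)=-p$ whenever $t(\sigma)=t$, and which vanishes on all other generators. Recall $\phi_m$ from \eqref{eqn:phi}. For $m\geq k$, evaluating on $\Gamma_k$ shows that
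\begin{equation}\label{eqn:estimate}
\Bigl|\phi_m(v)-\sum_{n>k,\ n+p\leq m}\theta_{(n,p)}(v)\Bigr|\leq k\|v\|_k\qquad(v\in G_k).
\end{equation}
Note that the sum is finite.

Fix a free ultrafilter $\FU$ on $\BN$. Choose pairwise disjoint non-empty open sets $O_l\subseteq K$ and points $s_l\in O_l$. Let $s_\infty=\lim_{l\to\FU}s_l$, which lies in none of the $O_l$. For $F\in C(K,X)$, put
\[
v_l(F)=q\bigl(F(s_l)-F(s_\infty)\bigr).
\]
As $X$ is regular, $F(K)\subseteq\lambda B_k(X)$ for some $\lambda$ and $k$, and then $\|v_l(F)\|_k\leq2\lambda$. By continuity, $\lim_{l\to\FU}\theta_t(v_l(F))=0$ for each $t$. Hence \eqref{eqn:estimate} shows that
\[
\Theta(F)=\lim_{m\to\FU}\ \lim_{l\to\FU}\phi_m(v_l(F))
\]
exists and satisfies $|\Theta(F)|\leq2k\lambda$. The map $\Theta$ is linear. For a bounded subset of $C(K,X)$, the same $\lambda$ and $k$ serve for all its elements, again by regularity. So $\Theta$ is bounded on bounded sets.

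Choose continuous functions $h_l\colon K\to[0,1]$ that vanish outside $O_l$ and satisfy $h_l(s_l)=1$. We saw in the proof of Theorem \ref{thm:notseq} that $z_{S_l}\to0$ in $X$. Thus the functions $F_N=\sum_{l\leq N}h_lz_{S_l}$ converge uniformly to a function $F\in C(K,X)$. We have $v_l(F_N)=0$ for $l>N$, whereas $v_l(F)=g$ for all $l$. Therefore $\Theta(F_N)=0$ and $\Theta(F)=1$, so $\Theta$ is not continuous.
\end{proof}

Dierolf and Doma\'nski \cite{DD} proved that $C(\beta\BN,X)$ would be bornological for every complete LB-space $X$ if the factorisation described below always existed. Theorem \ref{thm:CK} therefore has the following consequence.

\begin{cor}
There is a morphism between complete LB-spaces that sends bounded sets to relatively compact sets but does not factor through a Montel LB-space.
\end{cor}

\end{document}
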